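\documentclass{amsart}
\usepackage{amssymb,url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Cfl}{\mathcal{C}^{\mathrm{fl}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ov}{\overline}
\newcommand{\wotimes}{\mathbin{\widehat\otimes}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
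\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}

\title[A converse to generic smoothness]{A converse to generic smoothness for potentially crystalline deformation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kisin's potentially crystalline deformation rings are flat over $\Z_p$ and have regular generic fiber. We show that these are the only restrictions on the singularities of their components. For odd $p$, every algebraizable complete local domain with these two properties is, up to formal variables, an irreducible component of a potentially crystalline deformation ring of $\Gal_{\Q_p}$. For every $p$-adic field, we also determine exactly which rings arise as the full deformation ring in weight zero. Finally, we show that there is a further restriction when the Hodge--Tate weights are regular.
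\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a $p$-adic field, let $\F$ be a finite field of characteristic $p$, and let $\ov\rho:\Gal_K\to\GL_n(\F)$ be a continuous representation. To an inertial type $\tau$ and a $p$-adic Hodge type $\bv$, Kisin attaches a quotient $R_{\ov\rho}^{\tau,\bv}$ of the universal lifting ring, which parametrizes potentially crystalline lifts~\cite{kisin}. It is flat over $\Z_p$ by construction, and he proved that its generic fiber is regular and equidimensional. This has been extended to reductive groups~\cite{balaji,bellovin,bellovin-gee} and to Emerton--Gee stacks of tame type~\cite{wang}. In the potentially semi-stable case, Bellovin showed that an individual irreducible component can be singular already in characteristic $0$~\cite{bellovin}.

These theorems do not describe the singularity at the closed point, which is what matters for the Breuil--M\'ezard conjecture and for integral modularity lifting. The unrestricted lifting rings are always normal complete intersections~\cite{bip}. By contrast, our knowledge of the rings $R_{\ov\rho}^{\tau,\bv}$ comes from calculations in small dimension, in small weight, or for generic tame types~\cite{sander,hu-paskunas,llhlm,lmm,bll}. These calculations show that the rings need not be Cohen--Macaulay, but they leave open the question of which singularities occur.

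In this paper, we answer this question by proving a converse to Kisin's theorem. Let $\cO=W(\F)$. A complete local $\cO$-algebra with residue field $\F$ is \emph{algebraizable} if it is the completion of a finitely generated $\cO$-algebra at a maximal ideal. Two complete local $\cO$-algebras are \emph{equivalent}, written $A\sim A'$, if $A[[s_1,\dots,s_a]]\cong A'[[t_1,\dots,t_b]]$ for some $a,b\geq0$.

\begin{thm}\label{main}
Let $p$ be odd and let $A$ be algebraizable. The following are equivalent.
\begin{enumerate}
\item $A$ is flat over $\Z_p$, and $A[1/p]$ is regular and equidimensional.
\item There are $\ov\rho:\Gal_{\Q_p}\to\GL_n(\F)$, $\tau$, $\bv$, and a union $\Spec R$ of irreducible components of $\Spec R_{\ov\rho}^{\tau,\bv}$, such that $R\sim A$.
\end{enumerate}
If $A$ is a domain, then $\Spec R$ is a single irreducible component.
\end{thm}

The components we construct consist of ordinary representations, and we do not describe the remaining ones. When all Hodge--Tate weights are $0$, however, we can control the entire ring, for every $K$ and every $p$. We write $\widehat\Omega_A$ for the module of continuous differentials of $A$ over $\cO$.

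\begin{thm}\label{weight-zero}
Let $K/\Q_p$ be any finite extension and let $A$ be algebraizable. Then $A\sim R_{\ov\rho}^{\tau,0}$ for some $\ov\rho:\Gal_K\to\GL_n(\F)$ and some $\tau$ if and only if $A$ is flat over $\Z_p$, $A[1/p]$ is regular, and $\widehat\Omega_A[1/p]$ is stably free.
\end{thm}

Every non-zero ring $R_{\ov\rho}^{\tau,0}$ is algebraizable, so this is a complete classification. It includes all reduced finite flat local $\cO$-algebras with residue field $\F$, and all flat algebraizable complete intersections with regular generic fiber. It also includes $\cO[[x_1,\dots,x_d]]\times_\F\cO[[x_1,\dots,x_d]]$. Thus a potentially crystalline deformation space can consist of two formally smooth components meeting in arbitrarily large codimension.

The representations in both theorems have large dimension, wildly ramified type, and repeated Hodge--Tate weights. The last feature cannot be avoided:

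\begin{thm}\label{regular}
Let $K=\Q_p$, let $\bv$ have distinct Hodge--Tate weights, and let $\Spec R$ be a union of irreducible components of $\Spec R_{\ov\rho}^{\tau,\bv}$. Then $\det\widehat\Omega_R[1/p]$ is a square in $\Pic R[1/p]$. Consequently, Theorem~\ref{main} becomes false if $\bv$ is required to be regular.
\end{thm}

Theorem~\ref{main} is a form of Murphy's law in the sense of Vakil~\cite{vakil}. Results of this kind are known for deformation rings of abstract profinite groups~\cite{bcds,dorobisz,em} and for unramified deformation rings of number fields~\cite{iorga}. There the group or the field is chosen to fit the ring, and the ring represents an explicit functor. Here the field is fixed, and the ring is specified only through its characteristic $0$ points. We therefore have to compute a flat closure exactly.

The proof passes through rings killed by a power of $p$. In \S\ref{dilatations} we show that $A$ can be recovered as a dilatation along a suitable $\cO/p^N$-algebra $B$, by the Newton iteration of Tougeron and Elkik~\cite{elkik}. In \S\ref{deformations} we realize $B$ as a deformation ring of a representation $\ov T$ of a quotient of $\Gal_K$ with finite inertia group. Equations are encoded there by linear conditions on monomials, as in the theorem that every projective variety is a quiver Grassmannian~\cite{reineke,hille}.

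In \S\ref{lattices} we replace $T$ by its Heller translate $M$, the kernel of a surjection onto $T$ from a lattice which is projective for the finite inertia group. We show that the flat deformation ring of $\ov M$ is the required dilatation, which proves Theorem~\ref{weight-zero}. To reach an arbitrary tangent bundle, in \S\ref{components} we express it in terms of the Hodge bundles of a family of ordinary representations. We then form extensions of $M$ by this family, arranged so that the obstruction in $H^2$ forces the two families to agree modulo $p^N$. Theorem~\ref{regular} is proved in \S\ref{regular-weights}.

\section{Definitions}\label{definitions}

Let $E=\cO[1/p]$. Let $\cC$ be the category of complete local noetherian $\cO$-algebras with residue field $\F$, and let $\Cfl$ be the full subcategory of $\cO$-flat algebras. We write $\m$ for a maximal ideal, and a bar denotes reduction modulo $\m$. All representations are continuous. A \emph{lift} of $\ov\rho$ to $R\in\cC$ is a homomorphism to $\GL_n(R)$ reducing to $\ov\rho$. Two lifts are \emph{strictly equivalent} if they are conjugate by a matrix congruent to $1$ modulo $\m$. If $\ov\rho$ has only scalar endomorphisms, then so do its lifts.

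\begin{thm}[{\cite[Theorems 2.7.6 and 3.3.8]{kisin}}]\label{kisin}
The universal lifting ring $R_{\ov\rho}^\square$ has a unique $\cO$-flat quotient $R_{\ov\rho}^{\tau,\bv}$ whose points in finite $E$-algebras are the potentially crystalline lifts of type $(\tau,\bv)$. If it is non-zero, its generic fiber is regular and equidimensional of dimension $n^2+\dim\mathrm{Fl}_\bv$, where $\mathrm{Fl}_\bv$ is the variety of filtrations of type $\bv$.
\end{thm}

In weight $0$, potentially crystalline means that the inertia group $I_K$ has finite image. Hence a lift $\rho$ to $R\in\Cfl$ factors through $R_{\ov\rho}^{\tau,0}$ if and only if $\rho|_{I_K}$ is trivial on $\ker\tau$ and has the same trace as $\tau$.

Our other source of potentially crystalline representations is the following. Suppose that $V$ has an increasing filtration with graded pieces $U_1(k_1),U_2(k_2),\dots$, where $I_K$ has finite image on each $U_i$ and $k_i\geq k_{i+1}+2$. Over a finite extension of $K$, $V$ is ordinary and hence semi-stable~\cite{perrin-riou}. Its monodromy operator vanishes because no two slopes differ by $1$. Thus $V$ is potentially crystalline of type $\bigoplus_i U_i|_{I_K}$.

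We use local Galois cohomology in the following form; see~\cite[Chapter VII]{nsw}. The group $\Gal_K$ is topologically finitely generated. If $W$ is a representation on a finite free module over $R\in\cC$, then $H^2(\Gal_K,W)=W(-1)_{\Gal_K}$. Moreover, there is a map of finite free $R$-modules
\begin{equation}\label{complex}
\partial:L^1\to L^2,\qquad \rk L^1-\rk L^2=([K:\Q_p]+1)\rk W,
\end{equation}
whose kernel and cokernel, after any base change in $\cC$, are the $1$-cocycles and $H^2$. It is obtained by applying $\Hom_{\Gal_K}(-,W)$ to a finitely generated projective resolution, of length one, of the augmentation ideal of $\Z_p[[\Gal_K]]$.

Finally, we need a supply of tame representations. The map from $\Gal_K$ to its tame quotient splits, since that quotient has $p$-cohomological dimension $1$. We fix a closed subgroup $\Delta\subset I_K$ lifting tame inertia, and a Frobenius lift $\sigma$ normalizing $\Delta$.

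Let $r>\max(p,[K:\Q_p])$ be prime, and let $\ell$ be a prime factor of $(p^r-1)/(p-1)$. Then $p$ has order $r$ modulo $\ell$, and so does the cardinality $q$ of the residue field of $K$. In particular, $\ell>r$. The tame quotient $\Z/\ell\rtimes\Z/r$ of $\Gal_K$ acts on $S=\Z_p[\zeta_\ell]$, with a generator of inertia multiplying by $\zeta_\ell$ and $\sigma$ acting by $\zeta_\ell\mapsto\zeta_\ell^q$.

\begin{definition}
We call $S$ a \emph{tame lattice} of rank $r$. We write $z$ for a generator of the pro-$\ell$ part of $\Delta$, and $Q$ for the closed subgroup generated by $z$ and the pro-$r$ part of $\sigma$. For a tame lattice $S_i$ we write $r_i$, $z_i$, $Q_i$.
\end{definition}

The eigenvalues of $z$ on $S/p$ are distinct and different from $1$. Since $r$ is odd, none is the inverse of another. The group $Q$ has order prime to $p$, and $\Z_p[Q]\to\End_{\Z_p}S$ is surjective. If the image of a representation has order less than $r$, then $Q$ acts trivially on it and on all its lifts.

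\section{Dilatations}\label{dilatations}

We use a complete local version of the dilatations of~\cite[\S3.2]{blr}. The integer $N\geq1$ is part of the data.

\begin{definition}
Let $C\in\Cfl$ and let $J\subset C$ be a proper ideal containing $p^N$. A \emph{dilatation of $C$ along $J$} is the completion $D$ of $C[J/p^N]\subset C[1/p]$ at a maximal ideal over $\m_C$ with residue field $\F$.
\end{definition}

Then $D\in\Cfl$. For $R\in\Cfl$, a map $D\to R$ is the same as a map $\phi:C\to R$ such that $\phi(J)\subset p^NR$ and, for all $j\in J$, the elements $\phi(j)/p^N\in R$ and $j/p^N\in D$ have the same image in $\F$. The completed local ring of $D[1/p]$ at a closed point is that of $C[1/p]$ at the image of the point.

Let $C_0\in\Cfl$, and let $B\in\cC$ be a $C_0$-algebra killed by $p^N$. A \emph{dilatation of $B$ over $C_0$} is a dilatation of $C_0[[x_1,\dots,x_e]]$ along the kernel of a $C_0$-algebra surjection onto $B$.

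\begin{lemma}\label{invariance}
The set of equivalence classes of dilatations of $B$ over $C_0$ does not depend on the chosen surjection. It does not change if $B$ is replaced by $B[[y]]$.
\end{lemma}
\begin{proof}
Surjections from $C_0[[x]]$ and $C_0[[x']]$ combine to a surjection from $C_0[[x,x']]$. After translating $x'$ by elements of $C_0[[x]]$, its kernel is $(J,x')$, where $J$ is the kernel of the first surjection. By the universal property, the dilatations along $(J,x')$ are the power series rings $D[[x'/p^N-a]]$, where $D$ is a dilatation along $J$ and $a$ is a tuple in $\cO$. Likewise, the dilatations of $C_0[[x,y]]$ along the ideal generated by $J$ are the rings $D[[y]]$.
\end{proof}

\begin{prop}\label{tube}
Let $C\to A_0=C/\fa$ be a surjection of flat finitely generated $\cO$-algebras with smooth generic fibers, and suppose that $(\fa/\fa^2)[1/p]$ is free of rank $c$ over $A_0[1/p]$. Let $A$ and $\widehat C$ be the completions at an $\F$-point of $\Spec A_0$. Then there are $N\geq1$ and an ideal $J\ni p^N$ of $C$, with the same radical as $(p,\fa)$, such that some dilatation of $\widehat C$ along $J\widehat C$ is isomorphic to $A[[t_1,\dots,t_c]]$.
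\end{prop}
\begin{proof}
Choose $f_1,\dots,f_c\in\fa$ giving a basis of $(\fa/\fa^2)[1/p]$, and write $A_0=\cO[x_1,\dots,x_e]/I$. The conormal sequence of $I$ is split exact after inverting $p$. We may therefore find $h\geq0$ and $u_1,\dots,u_e\in I$ such that
\begin{equation}\label{jacobian}
p^hg\equiv\sum_i\frac{\partial g}{\partial x_i}u_i\pmod{I^2}\quad\text{for all }g\in I,
\end{equation}
and such that $p^h\fa\subset(f_1,\dots,f_c)+\fa^2$. Take $k>2h$, and put
\[ N=2k,\qquad J=(f_1,\dots,f_c)+(p^k,\fa)^2. \]
The ring $D_0=C[J/p^N]$ is generated over $C$ by the $t_i=f_i/p^N$ and by $\fa/p^k$. These elements generate the kernel $\fb$ of the natural surjection $D_0\to A_0$. Since
\[ \fa/p^k\subset p^{k-h}\bigl((t_1,\dots,t_c)+\fb^2\bigr), \]
the map $A_0[t_1,\dots,t_c]\to\gr_\fb D_0$ is surjective. It is an isomorphism after inverting $p$, and its source is flat, so it is an isomorphism.

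Let $D$ be the completion of $D_0$ at the given point of $\Spec A_0$. It remains to find a section of $D\to A$, since then $A[[t_1,\dots,t_c]]\to D$ is an isomorphism on associated graded rings.

Suppose that $a\in D_0^e$ lifts $(x_i)\in A_0^e$, and that $g(a)\in p^j\fb$ for all $g\in I$, where $j\geq k$. Any lift to $C^e$ has this property for $j=k$. Put $a_i'=a_i-p^{-h}u_i(a)$. Then $a'\equiv a$ modulo $p^{j-h}\fb$. By \eqref{jacobian} and Taylor's formula, $g(a')\in p^{2j-2h}\fb\subset p^{j+1}\fb$ for all $g\in I$. The iteration converges in $D$, and its limit defines the section.
\end{proof}

\section{Deformation theory}\label{deformations}

Fix a finitely generated $\cO/p^N$-algebra $B_0$ and an $\cO$-algebra map $B_0\to\F$, and let $B$ be the completion of $B_0$ at its kernel. We call a representation $T:\Gal_K\to\GL_d(B_0)$, with $d\geq1$, \emph{good} if it has finite image and $T^\Delta=0$. We write $\ov T=T\otimes_{B_0}\F$ and $H_T=I_K\cap\ker T$. The goal of this section is the following:

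\begin{prop}\label{torsion}
Let $\Theta$ be good. There are good representations $\Theta\subset T_1\subset T$ with $T_1/\Theta=S_1\otimes B_0$ and $T/T_1=S_2\otimes B_0$, for tame lattices of ranks $r_1>|\Theta(\Gal_K)|$ and $r_2>|T_1(\Gal_K)|$, and an open subgroup $H\subset H_T$, normal in $\Gal_K$, with the following properties.
\begin{enumerate}
\item\label{t-end} $\End_{I_K}\ov T_1=\End_{I_K}\ov T=\F$, and $(z_2-1)T$ generates $T$ as an $I_K$-module.
\item\label{t-index} $p^N$ divides $[H_T:H]$.
\item\label{t-inertia} If a lift of $\ov T|_{I_K}$ to $R\in\cC$ is trivial on $H$, then it is trivial on $H_T$, and $p^NR=0$.
\item\label{t-lifts} Every lift of $\ov T$ to $R\in\cC$ which is trivial on $H$ is strictly equivalent to $\eta\otimes f_*T$, for a unique map $f:B\to R$ in $\cC$ and a unique character $\eta:\Gal_K/H\to1+\m_R$.
\item\label{t-tame} If $\Theta$ is tamely ramified, then no non-trivial $p$-group is a quotient of $I_K/H$.
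\end{enumerate}
\end{prop}

We obtain $T$ by applying one construction twice. It begins with a cocycle whose image is as large as possible.

\begin{lemma}\label{cocycle}
Let $G_1$ be a finite quotient of $\Gal_K$, and let $\Lambda$ be a $\Z_p[G_1]$-module of finite cardinality. Let $S$ be a tame lattice of sufficiently large rank $r>|G_1|$, let $L/K$ be the extension cut out by $G_1$ and $S$, and put $X=\Hom_{\Z_p}(S,\Lambda)$. Then there is a cocycle $c:\Gal_K\to X$, vanishing on $\Delta$ and $\sigma$, such that $c(I_L)=X$.
\end{lemma}
\begin{proof}
We have $\Gal(L/K)=G_1\times(\Z/\ell\rtimes\Z/r)$, and the submodules of $X$ are the $\Hom(S,\Lambda')$ for submodules $\Lambda'\subset\Lambda$. Write the cosocle of $\Lambda$ as $\bigoplus_jY_j^{m_j}$, where the $Y_j$ are distinct simple modules with endomorphism fields $F_j$. Then the cosocle of $X$ is $\bigoplus_jX_j^{m_j}$, where $X_j=\Hom(S,Y_j)$ is simple with endomorphism field $F_j$. Assume $r\geq m_j$ for all $j$.

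By the Euler characteristic formula, $\dim_{F_j}H^1(\Gal_K,X_j)\geq r$. Restriction to $\Gal_L$ is injective on this group, because the normal subgroup $\Z/\ell$ of $\Gal(L/K)$ has no invariants. Choosing $m_j$ independent classes for each $j$, we get a class which maps $\Gal_L$ onto the cosocle of $X$. It lifts to a class $c\in H^1(\Gal_K,X)$, because $H^2$ vanishes on submodules of $X$ by duality. Then $c(\Gal_L)=X$.

The group $X/c(I_L)$ is a quotient of $\Gal_L/I_L$, so $z$ acts trivially on it, and it is zero. Finally, the restriction of $c$ to the closed subgroup generated by $\Delta$ and $\sigma$ is a coboundary, because $z$ generates a normal pro-$\ell$ subgroup with no invariants.
\end{proof}

Let $T$ be good, and let $\Lambda\subset B_0^d$ be a finite $\Gal_K$-stable subgroup containing the standard basis. Apply Lemma~\ref{cocycle} with $G_1=T(\Gal_K)$. Given a representation $V$ over a ring $R$ and an equivariant additive map $\phi:\Lambda\to V$, we write $(V,\phi)^+$ for the extension of $S\otimes R$ by $V$ defined by the cocycle $\phi\circ c$. We put $T^+=(T,\Lambda\hookrightarrow T)^+$. It is again good, and $c$ identifies $I_L/H_{T^+}$ with $X$.

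\begin{lemma}\label{one-step}
Let $R\in\cC$.
\begin{enumerate}
\item $\End_{I_K}\ov T{}^+=\F$, and $(z-1)T^+$ generates $T^+$ as an $I_K$-module.
\item If $\ov T{}^+|_{I_K}$ has a lift to $R$ which is trivial on $H_{T^+}$, then $p^NR=0$.
\item Every lift of $\ov T{}^+$ to $R$ which is trivial on $H_{T^+}$ is strictly equivalent to some $\eta\otimes(V',\phi)^+$. Here $\eta:\Gal_K/H_T\to1+\m_R$ is a character, $V'$ is a lift of $\ov T$ trivial on $H_T$, and $\phi$ lifts the map $\Lambda\to\ov T$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The group $X$ spans $\Hom(S,T)$ over $B_0$, which gives the second assertion. An endomorphism of $\ov T{}^+$ commuting with $z$ is block diagonal. If it also commutes with $I_L$, its two blocks are intertwined by every element of $\Hom(S,\ov T)$, so it is scalar.

(2) Let $V$ be such a lift, and write $V=V'\oplus V''$ with $V'=V^z$ and $V''=(z-1)V$. Let $x\in X$ act by $\mat{1+\alpha_x}{\beta_x}{\gamma_x}{1+\delta_x}$. We claim that $\alpha$, $\gamma$, and $\delta$ vanish. By induction on the powers of $\m$, we may assume that their entries lie in an ideal $\mathfrak{j}$ with $\m\mathfrak{j}=0$.

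Then $\gamma$ is a $z$-equivariant homomorphism $X\to\Hom(\ov V{}',\ov V{}'')\otimes\mathfrak{j}$. The eigenvalues of $z$ on the target are those on $S$, and the eigenvalues on the source are their inverses. Hence $\gamma=0$. Now $\alpha$ and $\delta$ are $\Delta$-equivariant homomorphisms. The element $z$ acts trivially on $\ov V{}'$, and the prime-to-$\ell$ part of $\Delta$ acts trivially on $\ov V{}''$. Neither has non-zero coinvariants on $X$, the latter because $T$ is good. This proves the claim.

It follows that $\beta$ is additive, and so killed by $p^N$. Some $\beta_x$ has a unit entry, so $p^NR=0$.

(3) Now let $V$ be a representation of $\Gal_K$. By the claim and Nakayama's lemma, $V'=\sum_x(x-1)V$. Thus $V'$ is $\Gal_K$-stable, and $I_L$ acts trivially on $V'$ and $V/V'$.

The image of $Q$ in $\Gal_K/I_L=(T(I_K)\times\Z/\ell)\rtimes\sigma^{\widehat\Z}$ is normal, because $T(Q)=1$. Since $Q$ has order prime to $p$, we have $V/V'\cong S\otimes R$ as representations of $Q$. Therefore $V/V'\cong\eta\otimes S$, where $\eta$ is the character by which $\Gal_K$ acts on $\Hom_Q(S,V/V')$. Both $\eta$ and $V'$ are trivial on $H_T$, which is generated by $I_L$ and $z$. After twisting, we may assume that $\eta=1$.

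The map $\beta:\Hom(S,\Lambda)\to\Hom(S,V')$ is $\Gal_K$-equivariant, and $Q$ acts trivially on $\Lambda$ and $V'$. As $\Z_p[Q]$ surjects onto $\End S$, the map $\beta$ is induced by an equivariant map $\phi:\Lambda\to V'$. The class of $V$ and the class of $\phi\circ c$ agree on $I_L$. They are equal, because $z$ generates a normal subgroup of $\Gal_K/I_L$ with no invariants on $\Hom(S,V')$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{torsion}]
Choose a finite presentation of $B_0$ as a ring. Let $U\subset B_0$ be the finite additive subgroup spanned by the monomials of degree at most $\nu$ in the generators. We take $\nu\geq1$ to be at least the degree of every relation, and so large that $U$ contains all entries of $\Theta(\Gal_K)$.

Let $e_i$ be the standard basis of $\Theta$, and let $\Lambda_1$ be the $\Gal_K$-stable subgroup generated by the $Ue_i$. Form $T_1=\Theta^+$ using $\Lambda_1$. Let $U\Lambda_1$ be the subgroup generated by products. Then
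\[ \Lambda_2=U\Lambda_1\oplus(S_1\otimes U)\subset T_1 \]
is $\Gal_K$-stable, and we use it to form $T=T_1^+$. Property~\eqref{t-end} follows from Lemma~\ref{one-step}(1).

Next apply Lemma~\ref{cocycle} with $G_1=T(\Gal_K)$, $\Lambda=\F_p$, and a tame lattice $S_3$ of rank $r_3\geq N$. Let $H$ be the kernel of the resulting cocycle on $I_L$. Then $H_T/H=\Hom(S_3,\F_p)\rtimes\langle z_3\rangle$, which gives~\eqref{t-index}. This group is generated by conjugates of $z_3$, whereas a lift of $\ov T|_{I_K}$ maps $H_T$ to a pro-$p$ group. Together with Lemma~\ref{one-step}(2), this gives~\eqref{t-inertia}. If $\Theta$ is tame, the wild inertia subgroup of $I_K/H$ is filtered by the three groups $X$ we have used. These have no $\Delta$-coinvariants, which gives~\eqref{t-tame}.

It remains to prove~\eqref{t-lifts}. Let $V$ be a lift of $\ov T$ trivial on $H$. Applying Lemma~\ref{one-step}(3) twice, we write
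\[ V=\eta\otimes(V_1,\phi_2)^+,\qquad V_1=\eta_1\otimes(V_0,\phi_1)^+. \]
The map $\phi_2:\Lambda_2\to V_1$ commutes with $Q_1$. It therefore carries $U\Lambda_1$ to $V_0$, and its restriction to $S_1\otimes U$ is $1\otimes f:S_1\otimes U\to S_1\otimes R$ for an additive map $f:U\to R$. Since $f(1)\equiv1$ modulo $\m$, equivariance for $\Gal_K$ forces $\eta_1=1$. After rescaling the basis of $S_1\otimes R$, we may assume that $f(1)=1$. After changing the basis of $V_0$, we may assume that $\phi_1(e_i)=e_i$.

Equivariance of $\phi_2$ for the subgroup $\Hom(S_1,\Lambda_1)$ of $T_1(I_K)$ says that
\[ \phi_2(uv)=f(u)\phi_1(v)\qquad(u\in U,\ v\in\Lambda_1). \]
Thus $\phi_1(ue_i)=\phi_2(ue_i)=f(u)e_i$, and $\phi_2(uu'e_i)=f(u)f(u')e_i$ for $u,u'\in U$. It follows that $f(uu')=f(u)f(u')$ whenever $u$, $u'$, and $uu'$ lie in $U$. By the choice of $U$, $f$ extends to a ring homomorphism $B_0\to R$. This lifts the map $B_0\to\F$, so it is $\cO$-linear and extends to $B$.

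We now have $V_0(g)e_i=\phi_1(\Theta(g)e_i)=f(\Theta(g))e_i$, so $V_0=f_*\Theta$. By equivariance, $\phi_1$ is given by applying $f$ to each coordinate, and hence so is $\phi_2$. Therefore $V=\eta\otimes f_*T$.

For uniqueness, note that $\eta$ is determined by the quotient $\eta\otimes S_2$ of $V$. The identifications of the graded pieces with $S_1\otimes R$ and $S_2\otimes R$ are unique up to scalars, so the normalization $f(1)=1$ determines $f$.
\end{proof}

\section{Deformation rings in weight zero}\label{lattices}

We keep the notation of Proposition~\ref{torsion}, and write $d=\rk T$. Put
\[ \Gamma=I_K/H,\qquad \Gamma_0=H_T/H,\qquad \cG=\Gal_K/H=\Gamma\rtimes\sigma^{\widehat\Z}. \]
Let $\Xi$ be the largest abelian pro-$p$ quotient of $\cG$ in which $\sigma$ is trivial. It is finite.

Let $P$ be the induction of $S_2\otimes\cO$ to $\cG$ from the closed subgroup generated by $z_2$ and $\sigma$. It is a projective $\cO[\Gamma]$-module. Let $n_2$ be its rank over $\cO$, and let $\tau_P$ be the inertial type $P[1/p]|_{I_K}$. The inclusion $S_2\otimes\F\subset\ov T$ induces a $\cG$-equivariant map $\ov\pi:\ov P\to\ov T$, which is surjective by Proposition~\ref{torsion}\eqref{t-end}. Choose a basis of $P$ in which $\ov\pi=(1\ 0)$.

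Let $C=\cO[[Z]]$, where $Z$ is a $d\times(n_2-d)$ matrix of variables. For $R\in\cC$, let $\cQ(R)$ be the set of matrices $Z$ over $\m_R$ such that the kernel of $(1\ Z):P_R\to R^d$ is $\Gamma$-stable and the resulting action of $\Gamma$ on $R^d$ extends to a lift of $\ov T$ to $\cG$.

\begin{lemma}\label{quot}
The functor $\cQ$ is represented by a quotient $C/J\cong B[\Xi][[y]]$, where $y$ is a finite set of variables.
\end{lemma}
\begin{proof}
Since $\End_\Gamma\ov T=\F$, the extension to $\cG$ is unique up to an unramified twist. We normalize it by requiring that $\eta(\sigma)=1$ in Proposition~\ref{torsion}\eqref{t-lifts}. A point of $\cQ(R)$ is then the same as a pair $(f,\eta):B[\Xi]\to R$, together with a lift of $\ov\pi$ to $\Hom_\Gamma(P,\eta\otimes f_*T)$, up to scalars. This module is free and commutes with base change, since $P$ is projective. So $\cQ$ is represented by $B[\Xi][[y]]$. The map from $C$ is surjective because it is injective on points.
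\end{proof}

Let $R\in\Cfl$ and let $Z$ be a matrix over $\m_R$. Write $\pi:P_R\to V=(R/p^N)^d$ for the reduction of $(1\ Z)$. Its kernel $M$ is free, with basis the columns of
\[ \iota_Z=\begin{pmatrix}p^N&-Z\\0&1\end{pmatrix}. \]
For any representation $M'$ of $\Gamma$ on a finite free $R$-module, $\Hom_R(M',P_R)$ is projective over $R[\Gamma]$. Hence $\Hom_\Gamma(M',P_R)$ is a direct summand of it over $R$, commutes with base change, and consists of norms.

\begin{lemma}\label{endos}
Suppose that $M$ is $\Gamma$-stable.
\begin{enumerate}
\item Let $\pi':P_R\to V'$ be a map of $R[\Gamma]$-modules, where $\Gamma_0$ acts trivially on $V'$. For every $\theta\in\Hom_\Gamma(M,P_R)$, the map $\pi'\theta$ extends to an element of $\Hom_\Gamma(P_R,V')$.
\item $\End_\Gamma M$ is a direct summand of $\End_RM$, and it commutes with base change in $\Cfl$.
\end{enumerate}
\end{lemma}
\begin{proof}
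(1) Let $\nu=\sum_{g\in\Gamma_0}g$. By Proposition~\ref{torsion}\eqref{t-index} and~\eqref{t-inertia}, $\nu$ kills $V$, so $\nu P_R\subset M$. Write $\theta=\sum_{g\in\Gamma}g\theta_0g^{-1}$ with $\theta_0\in\Hom_R(M,P_R)$. Then
\[ \pi'\theta=\sum_{g\in\Gamma/\Gamma_0}g\,(\pi'\theta_0\nu)\,g^{-1}, \]
and the right side is defined and $\Gamma$-equivariant on all of $P_R$.

(2) Let $\mathcal{I}$ be the image of $\Hom_\Gamma(M,P_R)$ in $\Hom_R(M,V)$. By (1) and the projectivity of $P$, it is also the image of the restriction map
\[ \Hom_\Gamma(P_R,V)/R\pi\to\Hom_R(M,V). \]
This is a map of free $R/p^N$-modules. It is injective modulo $\m$, because a $\Gamma$-map $\ov P\to\ov T$ which kills $\ker\ov\pi$ is a multiple of $\ov\pi$. Hence $\Hom_R(M,V)/\mathcal{I}$ is free over $R/p^N$. In the exact sequence
\[ 0\to\frac{\End_RM}{\End_\Gamma M}\to\frac{\Hom_R(M,P_R)}{\Hom_\Gamma(M,P_R)}\to\frac{\Hom_R(M,V)}{\mathcal{I}}\to0, \]
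the middle term is free over $R$ and the last term has projective dimension at most $1$. So the first term is free. After a base change $R\to R'$ in $\Cfl$, the submodules $(\End_\Gamma M)\otimes R'$ and $\End_\Gamma(M\otimes R')$ are both saturated with respect to $p$, and they agree after inverting $p$.
\end{proof}

Now let $D$ be any dilatation of $C$ along $J$. The universal $Z$ gives a point of $\cQ(D/p^N)$. So $V=(D/p^N)^d$ is a representation of $\cG$, normalized as in Lemma~\ref{quot}, and $M_D=\ker\pi$ is $\Gamma$-stable. We write $\sigma_V$ and $\sigma_P$ for the actions of $\sigma$ on $V$ and $P$.

The $\Gamma$-map $\sigma_V\pi\sigma_P^{-1}-\pi$ vanishes modulo $\m$, so it equals $\pi\xi$ for some $\xi\in\m\End_\Gamma P_D$. Then $(1+\xi)\sigma_P$ preserves $M_D$. Letting $\sigma$ act by this operator and using the basis $\iota_Z$, we obtain a representation $\rho_D:\cG\to\GL_{n_2}(D)$ of type $\tau_P$. We write $\ov M$ for its reduction.

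\begin{prop}\label{heller}
We have $R_{\ov M}^{\tau_P,0}\sim D$. More precisely, for $R\in\Cfl$, consider pairs $(\rho,\iota)$, where $\rho$ is a lift of $\ov M$ of weight $0$ and type $\tau_P$, and $\iota:\rho\to P_R$ is a $\Gamma$-map congruent to $\mat0001$ modulo $\m$. These pairs correspond bijectively to triples consisting of
\begin{itemize}
\item a map $D\to R$,
\item a block lower triangular matrix $\beta\equiv1\pmod{\m}$,
\item an element $u\in1+\m(\End_\Gamma M_D\otimes_DR)$.
\end{itemize}
The correspondence is given by $\iota=\iota_Z\beta$, $\rho|_\Gamma=\beta^{-1}\rho_D\beta$, and $\rho(\sigma)=\beta^{-1}\rho_D(\sigma)u\beta$.
\end{prop}
\begin{proof}
Pairs are represented by a power series ring $R_2$ over $R_{\ov M}^{\tau_P,0}$, and triples by a power series ring over $D$. So the first assertion follows from the second.

A triple is determined by its pair. Indeed, since $R$ is flat, $\iota$ determines $Z$ and $\beta$, and $Z$ determines the map $D\to R$. Then $\rho(\sigma)$ determines $u$. It therefore suffices to show that the universal pair over $R=R_2$ comes from a triple. Let $s:R\to D$ be the map classifying $(\rho_D,\iota_Z)$.

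We first show that $\iota$ has the stated form. We can write uniquely $\iota=\mat{a}{-Z}01\mat10{*}{*}$, where $a$ and $Z$ have entries in $\m$. Changing the bases of $\rho$ and $P_R$ by matrices congruent to $1$, we may temporarily assume that $\iota=\mat a001$. Let $(A_g\ B_g)$ and $(A_g'\ B_g')$ be the top block rows of the action of $g\in\Gamma$ on $P_R$ and on $\rho$. Equivariance of $\iota$ gives
\[ A_ga=aA_g',\qquad B_g=aB_g'. \]
We have $A_g\equiv\ov T(g)$ modulo $\m$. Since $s(a)=p^N$, we have $s(A_g')=s(A_g)$, and so $A_g'\equiv\ov T(g)$ as well.

Consider the linear map $\mathcal{L}:x\mapsto(A_gx-xA_g')_{g\in\Gamma}$ on $d\times d$ matrices. Its kernel modulo $\m$ consists of the scalars. Its restriction to the matrices with $x_{11}=0$ therefore has a left inverse $\mathcal{L}'$. From $\mathcal{L}(a)=0$ we obtain
\[ a=a_{11}\bigl(1-\mathcal{L}'\mathcal{L}(1)\bigr), \]
and the second factor is congruent to $1$. Thus $B_g\equiv0$ modulo $a_{11}$, and $g\mapsto A_g$ is a lift of $\ov T|_\Gamma$ to $R/a_{11}$. By Proposition~\ref{torsion}\eqref{t-inertia}, $p^N=a_{11}a'$ for some $a'\in R$. Applying $s$ gives $s(a')=1$, so $a'\equiv1$ modulo $\m$.

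Returning to the original bases, we conclude that $\iota=\iota_Z\beta$ with $\beta$ as in the statement. In particular, $\iota$ identifies $\rho|_\Gamma$ with the kernel $M$ of $\pi:P_R\to V=(R/p^N)^d$.

Next we show that the action of $\Gamma$ on $V$ extends to $\cG$. Let $V'$ be $V$ with $g\in\Gamma$ acting as $\sigma g\sigma^{-1}$, so that $\pi'=\pi\sigma_P:P_R\to V'$ is $\Gamma$-equivariant. The map $\theta=\iota-\sigma_P^{-1}\iota\rho(\sigma)$ lies in $\m\Hom_\Gamma(M,P_R)$, and $\pi'\theta=\pi'\iota$. By Lemma~\ref{endos}(1), $\pi'\iota=\psi\iota$ for some $\psi\in\m\Hom_\Gamma(P_R,V')$. Then $\pi'-\psi$ induces an isomorphism $V\to V'$ lifting $\ov T(\sigma)$, as required.

Hence the map $C\to R$ defined by $Z$ carries $J$ into $p^NR$. Its composite with $s$ is the natural map $C\to D$, so it extends to a map $D\to R$. Now $M=M_D\otimes_DR$ as $\Gamma$-modules. The two actions of $\sigma$ differ by a $\Gamma$-automorphism $u$ congruent to $1$, and $u$ has the stated form by Lemma~\ref{endos}(2).
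\end{proof}

\begin{proof}[Proof of Theorem~\ref{weight-zero}]
The three conditions on $A$ are invariant under equivalence. A non-zero ring $R_{\ov\rho}^{\tau,0}$ is a completed local ring of the flat closure of the finite type scheme of representations of $\tau(I_K)\rtimes\sigma^\Z$ of type $\tau$. The generic fiber of this scheme is affine. It maps to the conjugacy class of $\tau$, and is a torsor there under the centralizer of inertia. It is therefore smooth, and its tangent bundle is an extension of $\End(\rho)/\End_{I_K}(\rho)$ by $\End_{I_K}(\rho)$, where $\rho$ is the universal representation. This bundle is free, so the conditions are necessary.

Conversely, suppose that they hold, and write $A$ as a completion of a flat finitely generated $\cO$-algebra $A_0$. After localizing, we may assume that $A_0[1/p]$ is smooth. An isomorphism expressing the stable freeness of $\widehat\Omega_A[1/p]$ gives, after clearing denominators, a solution in $A$ of finitely many polynomial equations over $A_0$. By Artin approximation~\cite{artin}, we may replace $A_0$ by an \'etale neighborhood and assume that $\Omega_{A_0/\cO}[1/p]$ is stably free.

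The conormal module of an embedding of $\Spec A_0$ in affine space is then stably free after inverting $p$. Adding coordinates makes it free. Proposition~\ref{tube} gives a finitely generated $\cO/p^N$-algebra $B_0$ whose completion $B$ has a dilatation over $\cO$ equivalent to $A$. Apply Proposition~\ref{torsion} to $\Theta=S_0\otimes B_0$, for any tame lattice $S_0$. Then $\Xi$ is trivial by Proposition~\ref{torsion}\eqref{t-tame}. By Lemmas~\ref{quot} and~\ref{invariance} we can choose $D\sim A$, and Proposition~\ref{heller} finishes the proof.
\end{proof}

\section{Ordinary components}\label{components}

In this section, $K=\Q_p$ and $p$ is odd. Let $A$ satisfy condition (1) of Theorem~\ref{main}. We write it as a completion of a flat finitely generated $\cO$-algebra $A_0$, and after localizing we may assume that $A_0[1/p]$ is smooth and equidimensional.

\subsection{The tangent bundle}

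We begin with a family of crystalline representations whose tangent bundle matches that of $A_0[1/p]$.

\begin{lemma}\label{k-theory}
Every class of constant rank in $K_0(A_0[1/p])$ is congruent modulo $\Z$ to $\sum_{i<j}[\Hom(V_j,V_i)]$, for some decomposition $V_1\oplus\dots\oplus V_s$ of a non-zero free module into summands of constant rank.
\end{lemma}
\begin{proof}
Let $I$ be the ideal of classes of rank $0$. It is nilpotent~\cite[Chapter IX, \S4]{bass}. Let $\Sigma\subset I$ be the set of classes for which the assertion holds. It contains $0$, and concatenating decompositions shows that it is closed under addition.

Let $\alpha\in I$. For large $a$ and $b$, there are two-term decompositions of free modules with classes $(a+\alpha,\,b-\alpha)$ and $(a-\alpha,\,b-1+\alpha)$. Modulo $\Z$, they contribute
\[ b\alpha-a\alpha^\vee-\alpha\alpha^\vee\qquad\text{and}\qquad-(b-1)\alpha+a\alpha^\vee-\alpha\alpha^\vee. \]
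Hence $\alpha-2\alpha\alpha^\vee\in\Sigma$. If $\alpha\in I^k$, then $2\alpha\alpha^\vee\in I^{2k}$. By descending induction, $I^k\subset\Sigma$ for all $k\geq1$.
\end{proof}

Apply this to the tangent bundle of $A_0[1/p]$. Let $a_i=\rk V_i$ and $n_0=\sum a_i$, and let $e_i\in M_{n_0}(A_0[1/p])$ be the projector onto $V_i$. Choose $a\geq1$ such that every $p^ae_i$ has entries in $A_0$. Choose integers $k_1>\dots>k_s>0$ divisible by $(p-1)p^a$, and put $\mu_i=(1+p)^{k_i}$.

Let $Y_E\subset\GL_{n_0}\times\GL_{n_0}$ be the $E$-variety of pairs $(g,h)$ such that $g$ is semisimple with eigenvalues $\mu_i$ and eigenspaces $\mathcal{V}_i$ of dimension $a_i$, and $h$ preserves each $\mathcal{V}_1\oplus\dots\oplus\mathcal{V}_j$. Let $Y$ be its closure over $\cO$. The conjugacy class of $g$ has tangent bundle $\bigoplus_{i\neq j}\Hom(\mathcal{V}_j,\mathcal{V}_i)$, and $Y_E$ is open in the vector bundle $\bigoplus_{i\leq j}\Hom(\mathcal{V}_j,\mathcal{V}_i)$ over it. So $Y_E$ is smooth, and its tangent bundle has class
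\[ n_0^2+\sum_{i<j}[\Hom(\mathcal{V}_j,\mathcal{V}_i)]. \]
The pair $(\sum_i\mu_ie_i,\,1)$ defines a morphism $\Spec A_0\to Y$, which is constant modulo $p$ with value $(1,1)$. By construction, the tangent bundle of $Y_E$ pulls back to that of $A_0[1/p]$ in $K_0(A_0[1/p])/\Z$.

Let $R_0$ be the completed local ring of $Y$ at the $\F$-point $(1,1)$. Since $p$ is odd, the maximal pro-$p$ quotient of $\Gal_{\Q_p}$ is free of rank $2$~\cite[\S7.5]{nsw}. As generators we take $\sigma$ and an element $\gamma$ of inertia with cyclotomic character $1+p$. The image of inertia is then the closed normal subgroup generated by $\gamma$. Sending $(\gamma,\sigma)$ to $(g,h)$ defines a lift $\rho_0$ of the trivial representation to $R_0$, and makes $R_0$ a quotient of the universal lifting ring. At every closed point of $\Spec R_0[1/p]$, $\rho_0$ has an increasing filtration with graded pieces $U_i(k_i)$, where $U_i$ is unramified of dimension $a_i$.

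\subsection{Removing endomorphisms}

Let $S_0$ be a tame lattice of rank $r_0\geq n_0$. The groups $H^0$ and $H^2$ of $\Hom(S_0(2),\ov\rho_0)$ vanish. So $H^1(\Gal_K,\Hom(S_0(2),\rho_0))$ is free of rank $n_0r_0$ and commutes with base change. Its reduction is $\F^{n_0}\otimes H^1(\Gal_K,\Hom(S_0(2),\F))$, which we identify with the space of $n_0\times r_0$ matrices. Lift this identification to $R_0$.

Put $R_1=R_0[[b]]$, where $b$ is an $n_0\times(r_0-n_0)$ matrix of variables. The class $(1\ b)$ defines an extension
\[ 0\to\rho_0\to\rho_1\to S_0(2)\to0 \]
over $R_1$, of rank $n_1=n_0+r_0$. The ring $R_1[1/p]$ is equidimensional, and
\begin{equation}\label{dim-one}
\dim R_1[1/p]=\sum_{i<j}a_ia_j+n_0r_0.
\end{equation}

\begin{lemma}\label{rigid}
We have $\End\ov\rho_1=\F$ and $\Hom(\ov\rho_1,\ov\rho_1(-1))=0$. A map $\phi:R_1\to R$ in $\cC$ and a character $\eta:\Gal_K\to1+\m_R$ are determined by the isomorphism class of $\eta\otimes\phi_*\rho_1$.
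\end{lemma}
\begin{proof}
An endomorphism of $\ov\rho_1$ is determined by the matrix $x$ and the scalar $\lambda$ which it induces on the two graded pieces. These satisfy $x(1\ 0)=\lambda(1\ 0)$, so the endomorphism is scalar. Since $p$ is odd, $\ov\rho_1$ and $\ov\rho_1(-1)$ have no inertial character in common.

The last assertion says that a map of pro-representable functors is injective, so we may check it on tangent vectors. Suppose that $\eta\otimes\phi_*\rho_1$ is the constant deformation over $\F[\epsilon]$. Then both graded pieces are constant. Taking the determinant of the quotient shows that $\eta=1$. The subrepresentation is trivial, so $\phi$ is constant on $R_0$. Finally, $(1\ \phi(b))=x(1\ 0)$ for some matrix $x$, so $\phi(b)=0$.
\end{proof}

\subsection{The obstruction module}

Embed $\Spec A_0$ in $Y\times\mathbf{A}^{n_0(r_0-n_0)}\times\mathbf{A}^e$, using the map to $Y$ above, the map $b=0$, and a closed immersion into $\mathbf{A}^e$. After inverting $p$ the conormal module is stably free, and increasing $e$ makes it free. Proposition~\ref{tube} now gives a finitely generated $\cO/p^N$-algebra $B_0$. The entries of $g-1$, $h-1$, and $b$ vanish in $A_0/p$, so they are nilpotent in $B_0$. Thus $B_0$ is an algebra over a finite quotient of $R_1$. Its completion $B$ has a dilatation over $R_1$ which is equivalent to $A$.

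Suppose that $\Gal_K$ has $\kappa$ topological generators, and put $m=\kappa n_1^2$. The representation
\[ \Theta=\bigl(\rho_1(-1)\otimes_{R_1}B_0\bigr)^{\oplus m} \]
is good, because $p$ is odd. We apply \S\ref{deformations} to it, and take $P$, $C$, and $J$ as in \S\ref{lattices}. Let $w$ be a new variable, and let $J'$ be the kernel of the surjection of $R_1$-algebras
\[ (R_1\wotimes C)[[w]]\to B[[y]] \]
which kills $w$ and is given on $C$ by $C/J=B[\Xi][[y]]\to B[[y]]$, where $\Xi\mapsto1$. By Lemma~\ref{invariance}, there is a dilatation $D'$ along $J'$ with $D'\sim A$. Since $J\subset J'$, the map $C\to D'$ factors through a dilatation $D$ of $C$ along $J$.

We apply Proposition~\ref{heller} to this $D$. Let $R_2=D[[\beta-1,u-1]]$ be the ring representing pairs $(\rho,\iota)$, and let $M$ be the universal representation over it. The point of $\cQ(D/p^N)$ gives a map $f:B\to D/p^N$ and a character $\eta_0$ of $\Xi$. We write $V^*$ for the dual of a free module $V$ over a ring killed by $p^N$.

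\begin{lemma}\label{coinvariants}
Let $\mathcal{K}\subset\Gal_K$ be the closed normal subgroup generated by $z_1$ and $z_2$. One of the variables of $R_2$ over $D$, which we call $w$, can be chosen so that
\[ (M^\vee)_{\mathcal{K}}\cong(\eta\otimes f_*\Theta)^* \]
over $R_2/p^N$, where $\eta|_\Gamma=\eta_0|_\Gamma$ and $\eta(\sigma)=1+w$.
\end{lemma}
\begin{proof}
Let $\mathcal{K}_2$ be the closed normal subgroup generated by $z_2$. There is an exact sequence
\[ 0\to P_D^\vee\to M_D^\vee\to(\eta_0\otimes f_*T)^*\to0. \]
The module $P^\vee$ is induced from $S_2^\vee$, so it has no $\mathcal{K}_2$-coinvariants. Hence $(M_D^\vee)_{\mathcal{K}_2}=(\eta_0\otimes f_*T_1)^*$.

Since $\End_\Gamma\ov T_1=\F$, the ring $\End_\Gamma M_D$ acts on this module by scalars. Lift the resulting map $\End_\Gamma M_D\to D/p^N$ to a $D$-linear map $\lambda$ to $D$ with $\lambda(1)=1$. Then $w=\lambda(u)-1$ is part of a system of variables for $R_2$. As $\sigma$ acts on $M$ through $\rho_D(\sigma)u$, we get $(M^\vee)_{\mathcal{K}_2}=(\eta\otimes f_*T_1)^*$. Taking coinvariants under $z_1$ removes $S_1$.
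\end{proof}

Put $R_{12}=R_1\wotimes R_2\in\Cfl$. It is an algebra over $(R_1\wotimes C)[[w]]$, and we set $\fd=J'R_{12}$. Let $R_3$ be the power series ring over $D'$ in the variables of $R_2$ over $D$ other than $w$. Comparing universal properties, we see that $R_3$ is a dilatation of $R_{12}$ along $\fd$. By construction, $R_3\sim A$.

\begin{lemma}\label{obstruction}
Over $R_{12}$, we have $H^2(\Gal_K,\Hom(M,\rho_1))\cong(R_{12}/\fd)^m$. The ideal $\fd$ has a minimal system of generators $p^N,\delta_1,\dots,\delta_t$ with $t\leq m$.
\end{lemma}
\begin{proof}
The group $\mathcal{K}$ acts trivially on $\rho_1(-1)$. By Lemma~\ref{coinvariants}, $H^2=(M^\vee\otimes\rho_1(-1))_{\Gal_K}$ is therefore a sum of $m$ copies of
\[ W=\bigl((\eta\otimes f_*\rho_1)^*\otimes\rho_1\bigr)_{\Gal_K}, \]
where $f_*\rho_1$ is the base change of $\rho_1$ along $R_1\to B\to R_2/p^N$. The module $W$ is cyclic, because $\End\ov\rho_1=\F$.

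Let $R$ be a non-zero artinian quotient of $R_{12}$. Then $W\otimes R$ is free if and only if $p^NR=0$ and there is a residually non-zero map $\rho_1\to\eta\otimes f_*\rho_1$ over $R$. Such a map is an isomorphism. By Lemma~\ref{rigid}, it exists if and only if $\eta=1$ and the two maps $R_1\to R$ agree. Together, these conditions say exactly that $J'R=0$. Hence $W\cong R_{12}/\fd$.

As a module over $R_{12}/p^N$, $W$ has a presentation with $\kappa n_1^2=m$ relations, so $\fd/(p^N)$ is generated by $m$ elements. Finally, $p^N\notin\m\fd$, because $\fd R_3=p^NR_3$.
\end{proof}

\subsection{The extension class}

Let $\partial:L^1\to L^2$ be the map~\eqref{complex} for $\Hom(M,\rho_1)$. After removing a split summand, we may assume that $L^2$ has rank $m$. By Lemma~\ref{obstruction}, the image of $\partial$ is then $\fd L^2$. Preimages of a minimal system of generators of $\fd L^2$ form part of a basis of $L^1$, and the remaining basis vectors can be chosen in $\ker\partial$. So $L^1$ has coordinates $c_{ij}$, for $0\leq i\leq t$ and $1\leq j\leq m$, together with some further coordinates, in which the cocycle condition reads
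\begin{equation}\label{equations}
p^Nc_{0j}+\sum_{i=1}^t\delta_ic_{ij}=0\qquad(1\leq j\leq m).
\end{equation}

Define a residual cocycle $\ov c$ as follows. For $1\leq j\leq t$, let $\ov c_{jj}=1$, and let $\ov c_{0j}$ be the image in $\F$ of $-\delta_j/p^N\in R_3$. Let all other coordinates be $0$. This defines an extension $\ov\rho$ of $\ov M$ by $\ov\rho_1$, of dimension $n=n_1+n_2$.

Consider triples consisting of a point $\phi$ of $R_1$, a point $M$ of $R_{\ov M}^{\tau_P,0}$, and a cocycle $c$ with values in $\Hom(M,\phi_*\rho_1)$ which lifts $\ov c$. Let $R_4$ be the maximal flat quotient of the ring representing them.

\begin{prop}\label{extension}
We have $R_4\sim A$, and $\dim R_4[1/p]=\dim R_1[1/p]+n_2^2+2n_1n_2$.
\end{prop}
\begin{proof}
Adding the map $\iota$ to the data replaces $R_4$ by a power series ring $R_4'$ over it. A map from $R_4'$ to $R\in\Cfl$ is a map $R_{12}\to R$ together with a solution of~\eqref{equations} lifting $\ov c$.

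The matrix $(c_{ij})_{1\leq i,j\leq t}$ is congruent to $1$. The first $t$ equations therefore force $\delta_i\in p^NR$, with $\delta_i/p^N\equiv-\ov c_{0i}$ modulo $\m$. This says that $R_{12}\to R$ extends to $R_3$. Conversely, given a map $R_3\to R$, the equations determine the $m$ coordinates $c_{0j}$, with the required residues, and leave the others free. So $R_4'$ is a power series ring over $R_3$ in $\rk L^1-m=2n_1n_2$ variables, and $R_4\sim R_3\sim A$.

The formula for the dimension follows, since $\dim R_3[1/p]=\dim R_{12}[1/p]$ and $\dim R_{\ov M}^{\tau_P,0}[1/p]=n_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Theorem~\ref{kisin} shows that (2) implies (1). For the converse, let $\rho_4$ be the universal extension of $M$ by $\rho_1$ over $R_4$. We adjoin variables for an unramified character $\chi\equiv1$, an $n_2\times n_1$ matrix $v\equiv0$, and an $n_1\times n_1$ matrix $x\equiv1$ with $x_{11}=1$. Over the resulting power series ring $R\sim A$, we have the lift
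\[ \rho=\chi\otimes\mat10v1\mat x001\rho_4\mat x001^{-1}\mat10v1^{-1} \]
of $\ov\rho$.

We claim that $R_{\ov\rho}^\square\to R$ is surjective. It suffices to show that an $\F[\epsilon]$-point of $R$ is determined by the corresponding lift. By Lemmas~\ref{coinvariants} and~\ref{rigid},
\[ \Hom_{\Gal_K}(\ov\rho_1,\ov M)=\Hom_{\Gal_K}(\ov\rho_1,\ov M{}^{\mathcal{K}})=\Hom_{\Gal_K}(\ov\rho_1,\ov\rho_1(-1))^m=0. \]
So the subrepresentation lifting $\ov\rho_1$ is unique, and it determines $v$. By Lemma~\ref{rigid}, the upper left block then determines $\chi$, $\phi$, and $x$. The other two blocks determine $M$ and $c$. This proves the claim.

At each closed point of $\Spec R[1/p]$, the representation $\rho$ has an increasing filtration whose graded pieces are unramified twists of
\[ U_1(k_1),\ \dots,\ U_s(k_s),\ S_0(2),\ M. \]
Consecutive Tate twists differ by at least $2$. By \S\ref{definitions}, $\rho$ is potentially crystalline of type $\tau=1^{\oplus n_0}\oplus(S_0\otimes E)\oplus\tau_P$. Its Hodge type $\bv$ is constant, with multiplicities $a_1,\dots,a_s,r_0,n_2$. Since $R$ is flat and reduced, it is a quotient of $R_{\ov\rho}^{\tau,\bv}$.

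Finally, $R[1/p]$ is equidimensional because $A[1/p]$ is. By Proposition~\ref{extension} and~\eqref{dim-one}, its dimension is
\[ \dim R_4[1/p]+n_1n_2+n_1^2=n^2+\sum_{i<j}a_ia_j+n_0r_0+n_1n_2=n^2+\dim\mathrm{Fl}_\bv. \]
By Theorem~\ref{kisin}, $\Spec R$ is a union of irreducible components of $\Spec R_{\ov\rho}^{\tau,\bv}$. If $A$ is a domain, then so is $R$.
\end{proof}

\section{Regular weights}\label{regular-weights}

Lemma~\ref{k-theory} uses Hodge bundles of large rank. When the Hodge bundles are lines, the tangent bundle is constrained.

\begin{proof}[Proof of Theorem~\ref{regular}]
Put $R'=R[1/p]$. It is a direct factor of $R_{\ov\rho}^{\tau,\bv}[1/p]$, and we write $\mathcal{T}$ for the dual of $\widehat\Omega_R[1/p]$. Let $L/\Q_p$ be a finite Galois extension with $\tau(I_L)=1$, and let $L_0$ be its maximal unramified subfield.

By~\cite[\S\S2.5--2.7]{kisin}, the universal representation gives a finite projective $L_0\otimes R'$-module $\D$ with a Frobenius and an action of $\Gal(L/\Q_p)$, and a filtration with projective graded pieces on $\D_{\mathrm{dR}}=(L\otimes_{L_0}\D)^{\Gal(L/\Q_p)}$. These data are functorial in the family, and they specialize to Fontaine's construction at points valued in finite $E$-algebras. Put
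\[ \mathfrak{z}=\End_{L_0\otimes R'}(\D)^{\Gal(L/\Q_p)},\qquad\mathfrak{n}=\End(\D_{\mathrm{dR}})/\Fil^0. \]

A derivation $\delta\in\mathcal{T}$ defines a map $R'\to R'[\epsilon]$, and we write $\delta^*\D$ for the base change of $\D$ along it. Let $\mathcal{E}$ be the module of pairs consisting of such a $\delta$ and a $\Gal(L/\Q_p)$-equivariant isomorphism $\delta^*\D\cong\D[\epsilon]$ lifting the identity. It is an extension of $\mathcal{T}$ by $\mathfrak{z}$. Comparing the Frobenius operators and filtrations on the two sides gives a map $\mathcal{E}\to\mathfrak{z}\oplus\mathfrak{n}$. For $\xi\in M_n(R)$, conjugating the universal representation by $1+\epsilon\xi$ gives an element of its kernel. We obtain a complex of projective modules
\[ 0\to M_n(R')\to\mathcal{E}\to\mathfrak{z}\oplus\mathfrak{n}\to0. \]

At a closed point, Fontaine's functor is an equivalence between potentially crystalline deformations of the representation and deformations of its filtered module~\cite[\S2]{bellovin}. Essential surjectivity shows that the fiber of the complex is exact on the right, and full faithfulness shows that it is exact elsewhere. So the complex is exact, and $\det\mathcal{T}\cong\det\mathfrak{n}$.

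Since $\bv$ is regular, the graded pieces of $\D_{\mathrm{dR}}$ are line bundles $\mathcal{L}_1,\dots,\mathcal{L}_n$. Modulo squares,
\[ \det\mathfrak{n}=\bigotimes_{i<j}\mathcal{L}_i\otimes\mathcal{L}_j^{-1}\equiv(\det\D_{\mathrm{dR}})^{n-1}. \]
The determinant of the universal representation is a constant character times an unramified character $\eta:\Gal_{\Q_p}\to R^\times$. The module $(W(\ov\F_p)\wotimes R(\eta))^{\Gal_{\Q_p}}$ is invertible over the local ring $R$, hence free. Thus $\det\D_{\mathrm{dR}}$ is trivial, which proves the first assertion.

For the second assertion, consider the $E$-variety of pairs $(y,v)$, where $y=\mat abc{p-a}$ has determinant $0$ and $v$ is a vector with $yv=pv$. It is the total space of the line bundle $\mathcal{L}=\operatorname{im}y$ over a smooth affine quadric. Let $A$ be the completion of its closure over $\cO$ at the origin of the special fiber. Then $A$ satisfies condition (1) of Theorem~\ref{main}.

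Setting $v=0$ gives a map from $A$ to the normal hypersurface
\[ A'=\cO[[a,b,c]]/\bigl(a(p-a)-bc\bigr). \]
The pullback of $\det\widehat\Omega_A[1/p]$ along this map is $\mathcal{L}^{-1}$, and $\mathcal{L}$ is isomorphic to the ideal $(a,b)$ of $A'[1/p]$. Since $A'/p$ is a domain, $\Pic A'[1/p]=\Cl A'$. The blow-up of the maximal ideal of $A'$ is regular, with exceptional divisor $\mathbf{P}^1\times\mathbf{P}^1$. Restriction to this divisor gives a homomorphism
\[ \Cl A'\to\Pic(\mathbf{P}^1\times\mathbf{P}^1)/\Z(1,1)\cong\Z, \]
which sends the class of $(a,b)$ to $\pm1$. So $\det\widehat\Omega_A[1/p]$ is not a square. This property is invariant under equivalence, and therefore $A$ does not occur in any regular weight.
\end{proof}

\begin{thebibliography}{LLHLM23}

\bibitem[Art69]{artin} M.~Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).

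\bibitem[Bal12]{balaji} S.~Balaji, \emph{$G$-valued potentially semi-stable deformation rings}, Ph.D. thesis, University of Chicago.

\bibitem[Bas68]{bass} H.~Bass, \emph{Algebraic $K$-theory}, Benjamin, 1968.

\bibitem[BCdS10]{bcds} F.~Bleher, T.~Chinburg, and B.~de Smit, \emph{Inverse problems for deformation rings}, arXiv:1012.1290.

\bibitem[Bel16]{bellovin} R.~Bellovin, \emph{Generic smoothness for $G$-valued potentially semi-stable deformation rings}, Ann. Inst. Fourier 66 (2016).

\bibitem[BG19]{bellovin-gee} R.~Bellovin and T.~Gee, \emph{$G$-valued local deformation rings and global lifts}, Algebra Number Theory 13 (2019).

\bibitem[BIP21]{bip} G.~B\"ockle, A.~Iyengar, and V.~Pa\v{s}k\=unas, \emph{On local Galois deformation rings}, arXiv:2110.01638.

\bibitem[BLHL26]{bll} R.~Bartlett, B.~V. Le Hung, and B.~Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, with an appendix by A.~Dotto, arXiv:2604.17466.

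\bibitem[BLR90]{blr} S.~Bosch, W.~L\"utkebohmert, and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[Dor16]{dorobisz} K.~Dorobisz, \emph{The inverse problem for universal deformation rings and the special linear group}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem[Elk73]{elkik} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973).

\bibitem[EM16]{em} T.~Eardley and J.~Manoharmayum, \emph{The inverse deformation problem}, Compos. Math. 152 (2016).

\bibitem[Hil15]{hille} L.~Hille, \emph{Moduli of representations, quiver Grassmannians, and Hilbert schemes}, arXiv:1505.06008.

\bibitem[HP17]{hu-paskunas} Y.~Hu and V.~Pa\v{s}k\=unas, \emph{On crystabelline deformation rings of $\Gal(\ov\Q_p/\Q_p)$}, with an appendix by J.~Shotton, arXiv:1702.06019.

\bibitem[Ior23]{iorga} A.~Iorga, \emph{Murphy's law for Galois deformation rings}, arXiv:2310.07105.

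\bibitem[Kis08]{kisin} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem[LHMM23]{lmm} B.~V. Le Hung, A.~M\'ezard, and S.~Morra, \emph{Local model theory for non-generic tame potentially Barsotti--Tate deformation rings}, arXiv:2311.16617.

\bibitem[LLHLM23]{llhlm} D.~Le, B.~V. Le Hung, B.~Levin, and S.~Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).

\bibitem[NSW08]{nsw} J.~Neukirch, A.~Schmidt, and K.~Wingberg, \emph{Cohomology of number fields}, second edition, Springer, 2008.

\bibitem[PR94]{perrin-riou} B.~Perrin-Riou, \emph{Repr\'esentations $p$-adiques ordinaires}, Ast\'erisque 223 (1994).

\bibitem[Rei12]{reineke} M.~Reineke, \emph{Every projective variety is a quiver Grassmannian}, arXiv:1204.5730.

\bibitem[San14]{sander} F.~Sander, \emph{Hilbert--Samuel multiplicities of certain deformation rings}, Math. Res. Lett. 21 (2014).

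\bibitem[Vak06]{vakil} R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. 164 (2006).

\bibitem[Wan26]{wang} S.~Wang, \emph{On the Emerton--Gee stack of potentially semistable representations}, arXiv:2608.07936.

\end{thebibliography}

\end{document}
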